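\documentclass[12pt]{amsart}
\usepackage{amscd,amssymb}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{topicx}[equation]{\topicname}
\newcommand{\topicname}{}
\newenvironment{topic}[1]{\renewcommand{\topicname}{#1}\begin{topicx}}{\end{topicx}}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\II}{\mathbb I}
\newcommand{\Ih}{\hat{\mathcal I}}
\newcommand{\Eb}{\bar E}
\newcommand{\Gb}{\bar\Gamma}
\newcommand{\db}{\bar d}
\newcommand{\cb}{\bar c}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\muS}{\mu_{\Sph}}
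\newcommand{\Zpi}{\Z/p^\infty}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Cell}{\operatorname{Cell}}
\newcommand{\gl}{\operatorname{gl}_1}
\newcommand{\pic}{\operatorname{pic}}

\begin{document}

\title{Gross-Hopkins duality as a reciprocity law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectrum of units of Morava $E$-theory receives a map from a piece of the Brown-Comenetz dual of the sphere, its higher roots of unity. Its $K(n)$-localization is $E$-theory itself. We prove that the connecting map between these two is the trace map of Gross-Hopkins duality. This shows, without the period map, that the twist in the duality is the cyclotomic character. It also determines all maps into the units from connective $E(n-1)$-acyclic spectra, and it identifies the higher homotopies of the twist, through degree $n$, with those of the spherical cyclotomic character. These results hold at every prime and every height $n\ge1$.
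\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and a height $n\ge 1$. The determinant of the Morava stabilizer group occurs in $K(n)$-local homotopy theory in two ways:
\begin{enumerate}
\item it measures the difference between Brown-Comenetz duality and Spanier-Whitehead duality \cite{HG,Str};
\item it is the character by which the group acts on the roots of unity of height $n$ \cite{W,CSY}.
\end{enumerate}
The first fact comes from the rigid analytic period map of Gross and Hopkins \cite{GH}. The second comes from the Morava $K$-theory of Eilenberg-MacLane spaces \cite{RW}. The two characters are known to agree because each has been computed.

Dwyer, Greenlees and Iyengar \cite{DGI} set out to explain (1) conceptually. They trace the similarity of the two dualities to a Gorenstein property, and they treat the remaining difference as an orientability problem, like the one posed by the Spivak fibration of a Poincar\'e complex. Their framework does not say what this fibration is, and they quote its algebraic invariant from \cite{GH}. On the other side, Barthel, Carmeli, Schlank and Yanovski \cite{BCSY} refine (2) to a spherical cyclotomic extension, and point to the role of Tate twists in arithmetic duality as a guide to its use.

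Our goal is to join (1) and (2) by a map. We construct a canonical homomorphism from the local cohomology of Lubin-Tate space to the higher roots of unity, and prove that it induces Gross-Hopkins duality (\ref{Reciprocity}). Thus the dualizing object is the module of roots of unity, as it is for a local field. Because the homomorphism comes from a map of spectra, it carries more information than a comparison of characters. It gives a duality theorem for the spectrum of units (\ref{Units}), and it identifies the missing spherical fibration through degree $n$ (\ref{Thom}).

\begin{topic}{Some notation}
Spectra are localized at $p$. We write $\Sph$ for the sphere, $\otimes$ for the smash product, $\Hom(X,Y)$ for the mapping spectrum of two spectra, and $[X,Y]$ for its $\pi_0$. The Brown-Comenetz spectrum $\II$ is defined by $[X,\II]=\Hom(\pi_0X,\Zpi)$. Let $L_j$ be localization with respect to $K(0)\vee\dots\vee K(j)$, let $C_jX$ be the fibre of $X\to L_jX$, and let $MX$ be the fibre of $L_nX\to L_{n-1}X$. The Gross-Hopkins dualizing spectrum is $\Ih=\Hom(M\Sph,\II)$, so that $\Hom(X,\Ih)=\Hom(MX,\II)$.

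Put $q=p^n$ and $k=\F_q$. Let $E$ and $\Eb$ be the Morava $E$-theories of the Honda formal group of height $n$ over $k$ and over $\bar k$. These are commutative $\Sph$-algebras, and their spaces of automorphisms are discrete groups $\Gamma$ and $\Gb$ \cite{GoH}. Both groups contain the automorphism group $\Gamma_0$ of the formal group. Let $\sigma\in\Gb$ be induced by the $q$-th power map of $\bar k$. It is central, since all automorphisms of the formal group are defined over $k$. The maximal ideal of $E_0$ is $\mm$, and an $E_0$-module is \emph{torsion} if each element is killed by a power of $\mm$.
\end{topic}

\begin{topic}{Higher roots of unity}\label{Roots}
Let $R$ be a $K(n)$-local commutative $\Sph$-algebra, and let $\gl R$ be its ($p$-localized) spectrum of units. The \emph{discrepancy spectrum} of Ando, Hopkins and Rezk \cite{AHR} is $d(R)=C_n\gl R$. Write $\db=d(\Eb)$. We use two known facts about it.
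\begin{enumerate}
\item The connective cover $\muS=\tau_{\ge0}\db$ is equivalent to $\tau_{\ge0}\Sigma^n\II$. This is \cite[Thm.~E]{BCSY}; it was announced by Hopkins and Lurie, and its proof uses \cite{BSY}. In particular $\mu=\pi_n\db$ is isomorphic to $\Zpi$.
\item The group $\Gamma_0$ acts on $\mu$ by the determinant or its inverse, according to convention, and the $p$-th power map of $\bar k$ acts by $(-1)^{n-1}$ \cite{W}, \cite[\S5]{CSY}. In particular $\sigma$ acts trivially.
\end{enumerate}
The elements of $\mu$ killed by $p^j$ correspond to the homotopy classes of maps $\Sigma^n\Z/p^j\to\gl\Eb$. These are the $p^j$-th roots of unity of height $n$.
\end{topic}

\begin{topic}{The reciprocity map}
The Bousfield-Kuhn functor provides a logarithm $\ell:\gl R\to R$, which is natural in $R$ and is a $K(n)$-equivalence \cite{Kuhn,Rezk}. It identifies $M\gl R$ with $MR$. Putting $c(R)=C_{n-1}\gl R$, we obtain a natural cofibration sequence
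\begin{equation}\label{Basic}
 d(R)\longrightarrow c(R)\xrightarrow{\ \ell\ }MR\xrightarrow{\ \partial\ }\Sigma d(R).
\end{equation}
Write $\cb=c(\Eb)$. For $R=\Eb$ this gives (\S\ref{SReciprocity}) a short exact sequence of $\Gb$-modules
\begin{equation}\label{Extension}
 0\longrightarrow\mu\longrightarrow\pi_n\cb\xrightarrow{\ \ell\ }\pi_nM\Eb\longrightarrow0,
\end{equation}
and the subgroup of $\pi_nM\Eb$ fixed by $\sigma$ is $\pi_nME=H^n_\mm(E_{2n})$.
\end{topic}

\begin{defn}\label{DefRho}
The \emph{reciprocity map} $\rho:\pi_nME\to\mu$ is given by $\rho(x)=\sigma a-a$, where $a\in\pi_n\cb$ is any element with $\ell(a)=x$.
\end{defn}

\begin{thm}\label{Reciprocity}
The map $\rho$ is $\Gb$-equivariant and surjective. For every torsion $E_0$-module $A$, composition with $\rho$ is a bijection
\[
 \Hom_{E_0}(A,\pi_nME)\longrightarrow\Hom(A,\mu).
\]
Consequently, for every spectrum $V$ with $L_{n-1}V=0$, the Kronecker pairing followed by $\rho$ gives a natural equivariant isomorphism
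\[
 E^0(V)\cong\Hom(E_n(V),\mu).
\]
\end{thm}

In the language of \cite{DGI}, $ME$ is the dualizing module which the Gorenstein condition attaches to $E$ and its residue field $K$, while $\Cell_K\Hom(E,\II)$ is the coinduced one. The theorem says that an isomorphism $\mu\cong\Zpi$ determines an equivalence between the first and the $n$-fold suspension of the second. To orient $E$, one chooses roots of unity.

\begin{ex}
Let $n=1$. By Rezk's formula \cite{Rezk}, $\ell$ acts on $\pi_2\Eb=W(\bar k)$ as $1-\sigma$. The sequence \eqref{Extension} is the Artin-Schreier-Witt sequence tensored with $\Zpi$, and $\rho$ is an isomorphism.
\end{ex}

Put $\Z_p(-1)=\Hom(\mu,\Zpi)$. Let $\mathcal L$ be the module of top differential forms of $E_0$ over $W(k)$, and let $E^\vee_*X=\pi_*L_{K(n)}(E\otimes X)$. Together with \ref{Roots}(2), the next statement is the known theorem of Gross and Hopkins. We record it because it is the step which \cite{DGI} imports.

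\begin{cor}\label{GHCor}
There are isomorphisms of $\Gamma$-equivariant modules
\[
 \mathcal L\cong E_{2n}\otimes_{\Z_p}\Z_p(-1),\qquad
 E^\vee_*\Ih\cong\Sigma^{n^2-n}E_*\otimes_{\Z_p}\Z_p(-1).
\]
\end{cor}

\begin{topic}{Duality for the units}
Knowing the connecting map in \eqref{Basic} amounts to knowing the middle term. Let $E/\Sph$ be the cofibre of the unit map, and fix an isomorphism $\mu\cong\Zpi$.
\end{topic}

\begin{thm}\label{Units}
For connective spectra $V$ with $L_{n-1}V=0$, there is a natural isomorphism
\[
 [V,\gl E]\cong\Hom\bigl(\pi_nV\oplus\pi_n(E/\Sph\otimes V),\ \Zpi\bigr).
\]
Under this isomorphism and that of \ref{Reciprocity}, the logarithm is dual to the map $E_n(V)\to\pi_n(E/\Sph\otimes V)$.

In particular, a class in $E^0(V)$ is a logarithm if and only if it pairs to zero with every spherical class in $E_n(V)$. The cokernel of the logarithm is the Pontriagin dual of the image of $\pi_nV\to E_n(V)$.
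\end{thm}

The theorem applies to every connective finite complex of type $n$. In local class field theory the kernel of the reciprocity map consists of norms; here the logarithms play that part.

\begin{topic}{Orientability}
Corollary \ref{GHCor} does not always determine $\Ih$, because an invertible spectrum need not be determined by its Morava module. One also has to know the higher homotopies in the action of the stabilizer group on $\Hom(E,\Ih)$. The twist by the ordinary determinant can give the wrong answer here, even on a finite subgroup \cite{BBS,HLS}. The correction comes from the lower homotopy groups of $\muS$. Put
\[
 \Sph(-1)=\Sigma^n\Hom(\muS,\II).
\]
By \ref{Roots}(1) this is a copy of $\tau_{\le n}\Sph^\wedge_p$ with an action of $\Gb$, and its $\pi_0$ is $\Z_p(-1)$. It is a truncated spherical fibration over $B\Gb$, classified by the inverse of the \emph{spherical cyclotomic character}. Write $\tau_{[0,n]}=\tau_{\le n}\tau_{\ge0}$.
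\end{topic}

\begin{thm}\label{Thom}
There is an equivalence
\[
 \tau_{\le n}\bigl((\tau_{\ge0}\Eb\otimes\Sph(-1))^\wedge_p\bigr)\simeq
 \tau_{[0,n]}\bigl(\Eb\otimes_E\Sigma^n\Hom(E,\Ih)\bigr)
\]
of $\tau_{\ge0}\Eb$-modules with homotopy coherent semilinear action of $\Gb$.
\end{thm}

This Thom isomorphism can also be read backwards, to get information about roots of unity from duality. Let $R_\infty$ be the $K(n)$-local sphere with all $p$-power roots of unity of height $n$ adjoined \cite{W,CSY}. A \emph{spherical orientation} of $R_\infty$ \cite{BCSY} is an extension of a primitive system of such roots $\Sigma^n\Zpi\to\gl R_\infty$ over $\tau_{\ge0}\Sigma^n\II$.

\begin{cor}\label{NotOriented}
Suppose that $p=2$, that $n$ is even, and that $n+2$ is not a power of $2$. Then the subgroup $\{\pm1\}\subset\Gamma_0$ acts trivially on $\pi_*\muS$ but nontrivially on $\muS$. The ring $R_\infty$ has no spherical orientation.
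\end{cor}

\begin{rem}
Theorem \ref{Thom} falls short of a formula for $\Ih$ in two respects. It stops at degree $n$, where $\muS$ stops. It also treats $\Gb$ as a discrete group. This loses nothing on finite subgroups or on homotopy groups, but we do not prove a continuous version of the higher homotopies.
\end{rem}

\begin{topic}{Earlier work}
The closest predecessor is Westerland \cite[\S3.11]{W}, who builds the determinant sphere from $K(\Z_p,n+1)$ and compares it with $\Ih$ at large primes. That comparison uses the Gross-Hopkins calculation, as does Devalapurkar's treatment \cite{Dev} by derived algebraic geometry. The action on the Spanier-Whitehead dual of $E$, which is the other half of the orientability problem, is studied in \cite{BGHS}. Keidar \cite{Kei} develops the Galois theory of the spherical roots of unity.

Definition \ref{DefRho} is modelled on geometric class field theory \cite{Lang,Serre}. The use of the fundamental class of $K(\Z/p,n)$ goes back to the work of Ravenel and Wilson \cite{RW} on the Conner-Floyd conjecture.
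\end{topic}

\begin{topic}{Organization of the paper}
Section \ref{SAlgebra} has two lemmas from commutative algebra, and \S\ref{SChromatic} collects the homotopy theory. We prove \ref{Reciprocity} and \ref{GHCor} in \S\ref{SReciprocity}, and \ref{Units} in \S\ref{SUnits}. The proofs of \ref{Thom} and \ref{NotOriented} are in \S\ref{SOrient}.
\end{topic}

\begin{topic}{Some technicalities}\label{Tech}
We work in the $\infty$-category of spectra, and an action of a group $G$ is a functor on $BG$. Since $\sigma$ is central, an object $Z$ with an action of $\Gb$ has a commuting action of $\Z$, generated by $\sigma$. For spectra we identify $Z^{h\Z}$ and $Z_{h\Z}$ with the fibre and cofibre of $\sigma-1$. Thus $Z_{h\Z}\simeq\Sigma Z^{h\Z}$, compatibly with $\Gb$, and both constructions commute with exact functors.
\end{topic}

\section{Complete local rings}\label{SAlgebra}

The first lemma is a standard form of Lang's theorem.

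\begin{lem}\label{LangLemma}
Let $(R,\nn)$ be a complete noetherian local ring with residue field $\bar k$, and let $\sigma$ be an automorphism of $R$ which induces the $q$-th power map on $\bar k$.
\begin{enumerate}
\item If $N$ is a finitely generated $R$-module with a bijective semilinear action of $\sigma$, then $\sigma-1$ is surjective on $N$.
\item The map $w\mapsto\sigma(w)/w$ is surjective on $R^\times$, and on $1+J$ for each ideal $J\subset\nn$ with $\sigma J=J$.
\end{enumerate}
\end{lem}

\begin{proof}
A finite dimensional $\bar k$-vector space with a bijective semilinear action of $\sigma$ has a basis of fixed vectors \cite{Lang}. Since $x^q-x$ takes every value in $\bar k$, the map $\sigma-1$ is surjective on such a space. The groups $N$ and $1+J$ are complete for the filtrations $\nn^iN$ and $1+\nn^iJ$, whose quotients are vector spaces of this kind. Successive approximation gives surjectivity on both. For $R^\times$, take $J=\nn$ and note that $x^{q-1}$ takes every value in $\bar k^\times$.
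\end{proof}

\begin{lem}\label{Socle}
Let $N$ be an injective hull of $k$ over $E_0$, and let $t:N\to\mu$ be an additive map. Suppose that $t(x)\ne0$ for some $x$ with $\mm x=0$. Then $t$ is surjective, and $t_*:\Hom_{E_0}(A,N)\to\Hom(A,\mu)$ is bijective for every torsion module $A$. Moreover $\Hom(N,\mu)$ is a free $E_0$-module on $t$.
\end{lem}

\begin{proof}
For $A=k$, the map $t_*$ is a nonzero linear map between $k$-vector spaces of dimension one. Both functors of $A$ are exact, so $t_*$ is bijective when $A$ has finite length. Both take colimits to limits, so it is bijective for all torsion $A$. The case $A=N$ gives the last statement, since $\Hom_{E_0}(N,N)=E_0$ by Matlis duality. Finally, $N$ is $p$-divisible, so $t(N)$ is a nonzero divisible subgroup of $\mu$.
\end{proof}

\section{Chromatic preliminaries}\label{SChromatic}

\begin{topic}{Monochromatic layers}\label{Mono}
Recall from \cite{Str} that $\pi_jME=H^n_\mm(E_{j+n})$, equivariantly, and similarly for $\Eb$. These groups are $p$-divisible, and they vanish unless $j\equiv n\pmod2$. The module $\pi_nME$ is an injective hull of $k$.

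Suppose that $L_{n-1}V=0$. Then $\Hom(V,C_{n-1}Z)\simeq\Hom(V,Z)$ for every spectrum $Z$. In particular
\[
 [V,\gl R]=[V,c(R)],\qquad [V,R]=[V,MR]
\]
for $R$ as in \ref{Roots}. Since $L_{n-1}$ is smashing, $E\otimes V\simeq ME\otimes V$. This is built from $ME$, so its homotopy groups are torsion.
\end{topic}

\begin{lem}\label{Descent}
The maps $E\to\Eb^{h\Z}$ and $\gl E\to(\gl\Eb)^{h\Z}$ are equivalences. The map $\pi_*ME\to\pi_*M\Eb$ is injective, and its image is the subgroup fixed by $\sigma$.
\end{lem}

\begin{proof}
The ring $\Eb_*$ is $W(\bar k)[\![u_1,\dots,u_{n-1}]\!][u^{\pm1}]$, and $\sigma$ acts only on the coefficients. So the fixed subring is $E_*$, and the first statement follows from \ref{LangLemma}. Apply the exact functor $M$. The long exact sequence of $ME\to M\Eb\to M\Eb$ breaks into short exact sequences, because all three spectra have their homotopy in degrees congruent to $n$ modulo $2$.
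\end{proof}

Let $B=K(\Z/p,n)$, and let $\iota:S^n\to B$ be the fundamental class. By \cite{RW} (see \cite{HL} for a treatment at all primes), the spectrum $\Sigma^\infty B$ is $K(j)$-acyclic for $j<n$, and $\Eb^0(B)$ is a local ring which is finite and free over $\Eb_0$. The next lemma is the easy half of the Conner-Floyd conjecture \cite{CF}.

\begin{lem}\label{ConnerFloyd}
The Hurewicz image of $\iota$ in $\Eb_n(\Sigma^\infty B)$ is killed by $\mm$.
\end{lem}

\begin{proof}
Put $I_i=(p,v_1,\dots,v_{i-1})\subset BP_*$, with $I_0=0$ and $v_0=p$. It is enough to show that $I_n$ kills the image of $\iota$ in $BP$-homology. Write $[p](x)=\sum_l a_lx^{l+1}$. The module $P=BP_*(\Sigma^\infty B\Z/p)$ has generators $e_j$ of degree $2j-1$, for $j\ge1$, and these satisfy
\[
 a_0e_j+a_1e_{j-1}+\dots+a_{j-1}e_1=0.
\]
We have $a_l\in I_i$ for $l<p^i-1$, and $a_{p^i-1}\equiv v_i$ modulo $I_i$. Taking $j=p^i$ shows that $v_ie_1\in I_iP$. So if $I_i$ kills an element $y$ of some module, then $I_{i+1}$ kills $y\otimes e_1$. By induction, $I_n$ kills $e_1^{\otimes n}$ in the $n$-th tensor power of $P$ over $BP_*$. The cup product map $(B\Z/p)^{\wedge n}\to B$ takes this element to $\iota$, up to a unit.
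\end{proof}

Fix an isomorphism $\mu\cong\Zpi$, and let $\gamma:\db\to\Sigma^n\II$ be the map which induces it on $\pi_n$. We need one degree more than \ref{Roots}(1) provides. The input is \cite[Prop.~8.14]{BSY}, which states that $\Map(\Z/p,\pic\Eb)\simeq K(\Z/p,n+1)$.

\begin{lem}\label{OneMore}
The map $\gamma$ is bijective on $\pi_j$ for $j\ge0$ and injective on $\pi_{-1}$. In particular $\pi_j\db$ is finite for $-1\le j<n$.
\end{lem}

\begin{proof}
A self-map of $\tau_{\ge0}\Sigma^n\II$ is determined by its effect on $\pi_n$, so it is multiplication by an element of $\Z_p$. With \ref{Roots}(1), this proves the statement for $j\ge0$.

Let $e=C_n\pic\Eb$. The group $\pi_0\pic\Eb$ is the $p$-localization of $\Z/2$, and its Eilenberg-MacLane spectrum is $L_n$-acyclic. Hence $\Sigma\db\to e$ is bijective on $\pi_j$ for $j\ge1$ and injective on $\pi_0$. The map $\Sigma\gamma$ therefore extends to a map $e\to\Sigma^{n+1}\II$. Let $F$ be the fibre of the extension. Then $\pi_jF=0$ for $j>0$, and it suffices to show that the $p$-primary torsion group $\pi_0F$ is zero. Consider the exact sequence
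\[
 [\Sigma\Z/p,\Sigma^{n+1}\II]\longrightarrow[\Z/p,F]\longrightarrow[\Z/p,e].
\]
The left group vanishes because $n\ge1$. The right group is $[\Z/p,\pic\Eb]$, which vanishes by the result just quoted. The middle group is $\Hom(\Z/p,\pi_0F)$, so $\pi_0F=0$.
\end{proof}

\section{The reciprocity law}\label{SReciprocity}

The homotopy sequence of \eqref{Basic} for $\Eb$ contains
\[
 \pi_{n+1}M\Eb\to\mu\to\pi_n\cb\to\pi_nM\Eb\to\pi_{n-1}\db .
\]
The first group is zero (\ref{Mono}). The last map is zero, because its source is divisible and its target is finite. This gives \eqref{Extension}. By \ref{Descent}, the element $\sigma a-a$ in \ref{DefRho} lies in $\mu$. It does not depend on the choice of $a$, because $\sigma$ acts trivially on $\mu$. So $\rho$ is a well-defined homomorphism.

\begin{proof}[Proof of \ref{Reciprocity}]
The map $\rho$ is equivariant because $\sigma$ is central. We will find an element $x\in\pi_nME$ with $\mm x=0$ and $\rho(x)\ne0$.

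Let $\epsilon\in\mu$ have order $p$. Since $\mu$ is the top homotopy group of $\db$, there is a map $\Sigma^n\Z/p\to\db$ which sends $1$ to $\epsilon$ on $\pi_n$. Let $z$ be the composite
\[
 \Sigma^\infty B\longrightarrow\Sigma^n\Z/p\longrightarrow\db\longrightarrow\cb,
\]
so that $z\circ\iota=\epsilon$ in $\pi_n\cb$. Since $L_{n-1}\Sigma^\infty B=0$, we have (\ref{Mono})
\[
 [\Sigma^\infty B,\cb\,]=[\Sigma^\infty B,\gl\Eb]=1+J,
\]
where $J$ is the augmentation ideal of $\Eb^0(B)$. These identifications respect $\sigma$. Apply \ref{LangLemma}(2) to the complete local ring $\Eb^0(B)$. In additive notation, it gives a map $w:\Sigma^\infty B\to\cb$ with $\sigma w-w=z$.

Put $a=w\circ\iota\in\pi_n\cb$ and $x=\ell(a)$. Then $\sigma a-a=\epsilon$. Hence $x$ is fixed by $\sigma$, and $\rho(x)=\epsilon\ne0$. The map $\ell w:\Sigma^\infty B\to M\Eb$ extends to a map of $\Eb$-modules $\Eb\otimes\Sigma^\infty B\to M\Eb$, which takes the Hurewicz image of $\iota$ to $x$. So $\mm x=0$, by \ref{ConnerFloyd}.

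Lemma \ref{Socle} now gives surjectivity and the first bijection. If $L_{n-1}V=0$, then
\[
 E^0(V)=[V,ME]=\Hom_{E_*}(E_*(V),\pi_*ME)=\Hom_{E_0}(E_n(V),\pi_nME),
\]
because $\pi_*ME$ is injective and lies in degrees of one parity. The module $E_n(V)$ is torsion, and the second isomorphism follows.
\end{proof}

\begin{proof}[Proof of \ref{GHCor}]
By \ref{Socle}, the $E_0$-module $\Hom(\pi_nME,\mu)$ is free on the invariant element $\rho$. Tensoring with $\Z_p(-1)$ gives an equivariant isomorphism
\begin{equation}\label{Generator}
 \pi_{-n}\Hom(E,\Ih)=\Hom(\pi_nME,\Zpi)\cong E_0\otimes_{\Z_p}\Z_p(-1).
\end{equation}
Local duality identifies the middle term with $\mathcal L\otimes_{E_0}E_{-2n}$, equivariantly \cite{Str}, \cite[\S3]{DGI}. This gives the first formula.

Since $\Ih$ is invertible, $\Hom(E,\Ih)$ is the $K(n)$-local smash product of $\Ih$ with $\Hom(E,L_{K(n)}\Sph)$ \cite[\S4]{DGI}. The latter is equivalent to $\Sigma^{-n^2}E$ as an $E$-module, compatibly with the action of $\Gamma$ up to homotopy \cite[Prop.~16]{Str}. So the left side of \eqref{Generator} is $E^\vee_{n^2-n}\Ih$, and the second formula follows by periodicity.
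\end{proof}

\begin{rem}
The centre of $\Gamma_0$ acts trivially on $\mathcal L$, and this settles the exponent in \ref{Roots}(2). If a scalar $\lambda$ acts on $E_{-2}$ by $\lambda$, then $\Gamma_0$ acts on $\Z_p(-1)$ by the determinant. The sign in \ref{Roots}(2) disappears after tensoring with $W(k)$, because for even $n$ this ring has a unit which Frobenius negates.
\end{rem}

\section{The spectrum of units}\label{SUnits}

By \ref{Descent}, the sequence \eqref{Basic} for $E$ is obtained from the one for $\Eb$ by taking fibres of $\sigma-1$. In particular $\Sigma d(E)\simeq\db_{h\Z}$.

\begin{lem}\label{Boundary}
Up to sign, the map $\partial:\pi_nME\to\pi_n(\db_{h\Z})$ is $\rho$ followed by the natural map $\pi_n\db\to\pi_n(\db_{h\Z})$.
\end{lem}

\begin{proof}
Let $Q$ be the pullback of $\cb\to M\Eb\leftarrow ME$. Equivalently, $Q$ is the fibre of $\ell\circ(\sigma-1):\cb\to M\Eb$. So $\sigma-1$ induces a map $Q\to\db$, with fibre $c(E)$. This gives a map of cofibration sequences
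\[
\begin{CD}
 \db @>>> Q @>>> ME\\
 @| @VVV @VV{\pm\partial}V\\
 \db @>{\sigma-1}>> \db @>>> \db_{h\Z}.
\end{CD}
\]
By \eqref{Extension}, any $x\in\pi_nME$ lifts to $\pi_nQ$. If $a\in\pi_n\cb$ is the image of such a lift, then the image of the lift in $\pi_n\db$ is $\sigma a-a=\rho(x)$.
\end{proof}

\begin{proof}[Proof of \ref{Units}]
The maps $\gamma\sigma$ and $\gamma$ agree on $\pi_n$, so they are homotopic. A choice of homotopy makes $\gamma$ a $\Z$-equivariant map, for the trivial action on $\Sigma^n\II$. Taking fixed points gives
\[
 g:d(E)\longrightarrow\Sigma^{n-1}\II\oplus\Sigma^n\II.
\]
By \ref{OneMore}, the fibre of $\gamma$ has no homotopy in degrees $\ge-1$. The same is then true of the fibre of $g$.

Let $P$ be the pushout of $d(E)\to c(E)$ along $g$. The fibre of $c(E)\to P$ is the fibre of $g$. Since $V$ is connective,
\[
 [V,\gl E]=[V,c(E)]=[V,P].
\]
The spectrum $P$ is the fibre of
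\[
 \Sigma g\circ\partial:ME\longrightarrow\Sigma^n\II\oplus\Sigma^{n+1}\II.
\]
The second component is null, since $\pi_{n+1}ME=0$. By \ref{Boundary}, the first is, up to sign, the map $t:ME\to\Sigma^n\II$ which induces $\rho$ on $\pi_n$. Thus $P\simeq\Sigma^n\II\oplus\operatorname{fib}(t)$, and the logarithm is the projection to $\operatorname{fib}(t)$ followed by the map to $ME$.

Now factor $t$ through its $E$-linear adjoint:
\[
 ME\longrightarrow\Hom(E,\Sigma^n\II)\longrightarrow\Sigma^n\II.
\]
By \ref{Reciprocity}, applied to all suspensions of $V$, the first map induces an equivalence on $\Hom(V,-)$. The second has fibre $\Hom(E/\Sph,\Sigma^n\II)$. Hence
\[
 [V,P]\cong[V,\Sigma^n\II]\oplus[E/\Sph\otimes V,\Sigma^n\II],
\]
which is the asserted isomorphism, with the asserted description of the logarithm. The remaining statements come from dualizing the exact sequence $\pi_nV\to E_n(V)\to\pi_n(E/\Sph\otimes V)$.
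\end{proof}

\section{The spherical cyclotomic character}\label{SOrient}

The homotopy chosen in the last proof need not respect $\Gb$. To keep track of the group action we pass instead to larger and larger finite fields. For a spectrum $Z$ with an action of $\Gb$, put
\[
 Z^f=\operatorname*{colim}_r Z^{h(r\Z)},
\]
where $r$ runs over the positive integers, ordered by divisibility. By \ref{Tech}, $\Gb$ acts on $Z^f$, and there is an equivariant map $Z^f\to Z$. The functor $Z\mapsto Z^f$ is lax symmetric monoidal. The proof of \ref{Descent} shows that $\Eb^{h(r\Z)}$ is the Morava $E$-theory $E(\F_{q^r})$, so $\Eb^f$ is the colimit of these.

\begin{lem}\label{Smooth}
Let $Z$ be a spectrum with an action of $\Gb$.
\begin{enumerate}
\item If $\pi_{j+1}Z$ is finite and a positive power of $\sigma$ acts trivially on $\pi_jZ$, then $\pi_jZ^f\to\pi_jZ$ is bijective.
\item If $Z$ is an $\Eb$-module and the action is semilinear, then the natural map $\Eb^f\otimes_EZ^{h\Z}\to Z^f$ is an equivalence.
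\end{enumerate}
\end{lem}

\begin{proof}
For (1), take the colimit of the exact sequences
\[
 0\to H^1(r\Z,\pi_{j+1}Z)\to\pi_jZ^{h(r\Z)}\to H^0(r\Z,\pi_jZ)\to0.
\]
For $r$ divisible enough both actions are trivial, and restriction from $r\Z$ to $rs\Z$ is multiplication by $s$ on the finite group on the left. So the left terms have colimit zero.

For (2), note that $\pi_*Z^{h(r\Z)}$ is a $W(\F_{q^r})$-module with a semilinear action of the Galois group $\Z/r$. By Galois descent, it has no higher $\Z/r$-cohomology and is extended from its invariants. The homotopy fixed point spectral sequence identifies these invariants with $\pi_*Z^{h\Z}$. Thus $E(\F_{q^r})\otimes_EZ^{h\Z}\simeq Z^{h(r\Z)}$, and we pass to the colimit.
\end{proof}

\begin{proof}[Proof of \ref{Thom}]
Put
\[
 X=\Sigma^n\Hom(\db,\II),\qquad Y=\Sigma^{n+1}\Hom(M\Eb,\II),\qquad D=\Sigma^n\Hom(E,\Ih).
\]
The dual of $\partial:M\Eb\to\Sigma\db$ is an equivariant map $X\to Y$. We examine the two ends of the induced map $X^f\to Y^f$.

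The spectrum $X$ is connective, and $\tau_{\le n}X=\Sph(-1)$. The element $\sigma$ acts trivially on $\pi_0X=\Z_p(-1)$, and $\pi_jX$ is finite for $1\le j\le n+1$ by \ref{OneMore}. So \ref{Smooth}(1) gives an equivariant equivalence
\[
 \tau_{[0,n]}X^f\simeq\Sph(-1).
\]
By \ref{Descent} and \ref{Tech}, $(M\Eb)_{h\Z}\simeq\Sigma ME$. Dualizing gives an equivalence $Y^{h\Z}\simeq D$ of equivariant $E$-modules. So \ref{Smooth}(2) gives $Y^f\simeq\Eb^f\otimes_ED$. Extending scalars to $\Eb$ and truncating, we obtain an equivariant map
\[
 \theta:\Sph(-1)\longrightarrow\tau_{[0,n]}(\Eb\otimes_ED).
\]

We claim that $\theta$ takes the generator $\gamma\in\pi_0X$ to a generator of the free $\Eb_0$-module $\pi_0(\Eb\otimes_ED)$. Lift $\gamma$ to an element $\gamma'$ of
\[
 \pi_0X^{h\Z}=\Hom(\pi_n(\db_{h\Z}),\Zpi).
\]
Then $\theta(\gamma)=1\otimes(\gamma'\circ\partial)$, where $\gamma'\circ\partial$ lies in $\pi_0D=\Hom(\pi_nME,\Zpi)$. The restriction of $\gamma'$ to $\pi_n\db$ is the chosen isomorphism $\mu\cong\Zpi$. By \ref{Boundary}, $\gamma'\circ\partial$ is therefore $\pm\rho$ followed by this isomorphism. It is a generator by \eqref{Generator}, and the claim follows.

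The target of $\theta$ is a $p$-complete, $n$-truncated, equivariant module over $\tau_{\ge0}\Eb$. So $\theta$ extends to an equivariant module map
\[
 \tau_{\le n}\bigl((\tau_{\ge0}\Eb\otimes\Sph(-1))^\wedge_p\bigr)\longrightarrow\tau_{[0,n]}(\Eb\otimes_ED).
\]
If we forget the action, both sides are free of rank one over $\tau_{[0,n]}\Eb$, and the map takes a generator to a generator. It is therefore an equivalence.
\end{proof}

For the last proof, let $p=2$ and $G=\{\pm1\}$. We use two known calculations.
\begin{enumerate}
\item[(a)] There is an equivalence $\Hom(E^{hG},\Ih)\simeq\Sigma^{n+4}E^{hG}$ of $E^{hG}$-modules \cite{HLS}. Since $E^{hG}\to E$ is a faithful Galois extension, this amounts to an equivalence $\Hom(E,\Ih)\simeq\Sigma^{n+4}E$ of $G$-equivariant $E$-modules.
\item[(b)] Let $1\le a\le n$ and let $m$ be odd. In the homotopy fixed point spectral sequence for $\Eb^{hG}$, every generator of the $\Eb_0$-module $\pi_{2^{a+1}m}\Eb$ supports a nonzero $d_{2^{a+1}-1}$. This is read off from the complete description of the spectral sequence in \cite{HaS}.
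\end{enumerate}

\begin{proof}[Proof of \ref{NotOriented}]
Since $n$ is even, $-1$ has determinant $1$. It therefore acts trivially on $\mu$. A self-map of $\muS$ is determined up to homotopy by its effect on $\mu$, so $-1$ acts trivially on $\pi_*\muS$.

Suppose that the action of $G$ on $\muS$ is trivial. Then so is the action on $\Sph(-1)$. By \ref{Thom} and (a), some generator of $\pi_0(\Sigma^{2n+4}\Eb)$ lifts to a homotopy fixed point of $\tau_{[0,n]}\Sigma^{2n+4}\Eb$. This generator supports no nonzero $d_r$ with $r\le n+1$. Write $n+2=2^am$ with $m$ odd. The hypotheses give $a\ge1$ and $m\ge3$, so $2^{a+1}-1\le n+1$. The generator lies in $\pi_{-2^{a+1}m}\Eb$, and this contradicts (b).

Finally, $R_\infty$ is the fixed ring of the kernel of the action on $\mu$ \cite{CSY}, so it maps to $\Eb^{hG}$. A spherical orientation would give a $G$-equivariant map $\tau_{\ge0}\Sigma^n\II\to\gl\Eb$, with trivial action on the source. The source is connective and $L_n$-acyclic, so the map would lift equivariantly to $\muS$. By primitivity the lift would be bijective on $\pi_n$, and hence an equivalence. The action on $\muS$ would then be trivial, which we have just excluded.
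\end{proof}

\end{document}
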